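\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathrm{Leb}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Coupled logistic maps]{On invariant measures of weakly coupled
logistic maps on regular trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider logistic maps close to the Chebyshev map, diffusively coupled on a
regular tree of large degree. For an interval of weak couplings, with no noise
and no exclusion of parameters, we obtain invariant measures with absolutely
continuous finite dimensional marginals, positive entropy and positive Lyapunov
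exponents.
\end{abstract}

\maketitle

\section{Introduction}

Coupled map lattices are among the simplest models of chaos in spatially
extended systems. They were introduced by Kaneko~\cite{K}, with the logistic
map as the local dynamics. Their ergodic theory began with Bunimovich and
Sinai~\cite{BS} and is now well developed for weak couplings of uniformly
expanding or hyperbolic maps, see~\cite{PS,KKu,BK,KL} among others.

The subject of this paper is the case where the local map has a critical point.
We ask whether an infinite system of weakly coupled logistic maps, started at a
typical configuration, remains chaotic for all time. We shall give an
affirmative answer on regular trees (Bethe lattices) of large degree.

To formulate the problem, let $G$ be an infinite graph in which every vertex has
$d$ neighbors, let $I=[-1,1]$, and let $f(x)=1-ax^2$ with $0<a\le 2$. The
{\em diffusive coupling} of strength $\eps$ is the map $T:I^G\to I^G$ given by
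\begin{equation}\label{eqn:T}
(Tx)_v=(1-\eps)f(x_v)+\frac{\eps}{d}\sum_{v'\sim v}f(x_{v'}).
\end{equation}
Let $\Leb$ be the product of the normalized Lebesgue measures on $I$. By a
{\em natural measure} we mean a weak star accumulation point of
$\frac1n\sum_{s<n}T^s_*\Leb$. Natural measures exist by compactness, and they
are invariant under $T$ and under the automorphisms of $G$. The basic question
is whether their marginals on finite sets of vertices are absolutely
continuous. Invariant measures with this property are called SRB measures
in~\cite{BK}.

To measure instability, let $DT^n(x)e_v$ be the finitely supported vector
$\partial (T^nx)/\partial x_v$ in $\ell^2(G)$, and put
$$\chi_v(x)=\limsup_{n\to\infty}\frac1n\log\|DT^n(x)e_v\|.$$
Recall that the Chebyshev map $1-2x^2$ preserves the {\em arcsine law}
$dx/(\pi\sqrt{1-x^2})$, whose Lyapunov exponent is $\log 2$.

\begin{mainthm}
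There are absolute constants $c>0$ and $d_0$ with the following property. Let
$G$ be the $d$-regular tree, and assume that
\begin{itemize}
\item $d\ge d_0$;
\item $2^{-d^c}\le \eps\le d^{-3}$;
\item $2-\eps\le a\le 2$.
\end{itemize}
Then for every natural measure $\mu$ and every vertex $v$ we have:
\begin{enumerate}
\item[(i)] All finite dimensional marginals of $\mu$ are absolutely continuous.
The law of $x_v$ has density at most $d/\eps$, and on each interval it differs
from the arcsine law by at most $d^{-c}$.
\item[(ii)] If $\mathcal P$ is the partition of $I^G$ obtained by cutting the
range of $x_v$ into $K$ equal intervals, then
$h_\mu(T,\mathcal P)\ge\log (K\eps/2d)$. In particular, the time series of a
single site has infinite entropy.
\item[(iii)] The set $\{x:\chi_v(x)\ge\log 2-d^{-c}\}$ has measure at least
$1-d^{-c}$, both for $\mu$ and for $\Leb$.
\end{enumerate}
\end{mainthm}

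No parameter in the stated range is excluded. The interval $[2-\eps,2]$ contains
infinitely many windows in which $f$ has an attracting cycle. For such $a$, the
corresponding cycle of constant configurations attracts a neighborhood of itself
in the supremum norm. On every finite $d$-regular graph it therefore attracts a
set of positive Lebesgue measure. By (i), its basin on the tree has measure
zero. Thus the theorem is a property of the infinite system, and no uniform
expansion is available to prove it.

For piecewise expanding local maps, invariant measures with absolutely
continuous marginals were constructed by Keller and K\"unzle~\cite{KKu}, and
their uniqueness and mixing were proved by Keller and Liverani~\cite{KL}.
For logistic maps we know of no earlier proof, on any infinite graph and for any
$\eps>0$, that a natural measure of (\ref{eqn:T}) has absolutely continuous
marginals. Groote and Beck~\cite{GB} derived perturbative formulae for the
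one-site density of a chain of coupled Chebyshev maps, and coupled maps on trees
were investigated, mainly numerically, in~\cite{GCR}. In finite dimension,
absolutely continuous invariant measures in the presence of critical points are
known through exclusion of parameters~\cite{J}, through forcing by a strongly
expanding map~\cite{V}, or through external noise~\cite{KKi,BY,BV,S}. In
(\ref{eqn:T}) all the sites are alike, and none of them is known beforehand to
be chaotic.

We do not prove that the natural measure is unique or mixing. The argument also
leaves open the case of Euclidean lattices, and the limit $\eps\to0$ with $d$
fixed.

The Main Theorem will be proved by showing that the system produces its own
noise. This mechanism has been discussed heuristically for large networks, see
for example~\cite{WG}. Cutting an edge of the tree leaves a branch, whose root
receives a {\em control} in place of the missing neighbor, as in the dynamic
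cavity method~\cite{KM}. Our Theorem~\ref{theo:gap} says that under random
controls, the signal emitted by the root during a time of order $\log(1/\eps)$
has a characteristic function which stays away from the unit circle at all high
frequencies. Its proof uses a binding argument in the spirit of~\cite{J,BC}.
As in the study of stochastic stability~\cite{BY,BV,S}, a return to the critical
region is estimated by varying one earlier perturbation. Our
Theorem~\ref{theo:smooth} says that the law of the root is almost insensitive to
recent controls, so that they may as well be random. It is proved by induction
on time. If it holds for the $d-1$ children of the root, then
Theorem~\ref{theo:gap} applies to them. The sum of their signals then has a very
smooth density, as in the Fourier proof of the local limit theorem, and a change
of control is only a small translation of this sum.

In \S\ref{sec:prel} we introduce branches and state the two theorems, and in
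\S\ref{sec:main} we deduce the Main Theorem from them. Theorem~\ref{theo:gap} is
proved in \S\ref{sec:random}, and the induction leading to
Theorem~\ref{theo:smooth} occupies \S\ref{sec:induction}.

\section{Preliminaries and intermediate results}\label{sec:prel}

\subsection{Notation}
Put
$$N=\log_2\frac1\eps,\quad \sigma=\frac\eps d,\quad \eta=\frac1{30},\quad
\beta=\eps^{1/2-\eta},\quad \kappa=d^{-1/4}.$$
Since $\eps\le d^{-3}$, we have $\eps^{4/3}\le\sigma\le\eps$ and
$\eps^\eta\le d^{-1/10}$. Constants implied by $O(\cdot)$ are absolute, and
$o(1)$ refers to $d\to\infty$, which forces $N\to\infty$. We always assume that
$d$ is large enough.

Let $k$ be the least integer with $\sigma 2^k\ge\eps^{-\eta}$, so that
$N\le k\le 2N$. Let
$$\ell=\lfloor \eta N/4\rfloor,\qquad m=5k,\qquad
\gamma=N^{-7\cdot 8^{1+m/\ell}}.$$
As $m/\ell=O(1)$, there is an absolute constant $C_1\ge 56$ with
$\gamma\ge N^{-C_1}$. We take $c=1/(5C_1+15)$. The assumption $N\le d^c$ then
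gives
\begin{equation}\label{eqn:sizes}
N^3\le\gamma\, d^{1/5},\qquad N^2d^{-1/10}=o(d^{-2c}).
\end{equation}

\subsection{An auxiliary noise}
In order to work with continuous densities we add a noise of size
$\delta\in(0,\eps]$. No estimate will depend on $\delta$, and the noise will be
removed in \S\ref{sec:main}. Fix a smooth probability density $\varphi$
supported in $I$, and let $\varphi_\delta(x)=\varphi(x/\delta)/\delta$ and
$\lambda=1-\eps-\delta$. The {\em noisy system} is
\begin{equation}\label{eqn:noisy}
x_v(s+1)=\lambda f(x_v(s))+\sigma\sum_{v'\sim v}f(x_{v'}(s))+\delta\zeta_v(s).
\end{equation}
Here $x_v(0)$ is uniform on $I$, $\zeta_v(s)$ has density $\varphi$, and all
these variables are independent. We call $x_v(0),\zeta_v(0),\zeta_v(1),\ldots$
the {\em data} at $v$. The right hand side of (\ref{eqn:noisy}) is a convex
combination of points of $I$. For each fixed $s$, $x(s)\to T^sx(0)$ uniformly as
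$\delta\to0$.

We extend $f$ to a continuous map $\R\to I$ by putting $f(x)=1-a$ for $|x|>1$.

\subsection{Branches and policies}\label{subsec:branch}
A {\em branch} is a rooted tree in which each vertex has $d-1$ children. Let
$\mathcal C$ be the set of children of the root, and write $y_s$ for the state
of the root at time $s$. All other vertices evolve by (\ref{eqn:noisy}), while
\begin{equation}\label{eqn:root}
y_{s+1}=\lambda f(y_s)+\sigma u_s+\sigma\sum_{v\in\mathcal C}f(x_v(s))
+\delta\zeta(s).
\end{equation}
The numbers $u_s$ are the {\em controls}. They lie in $I$ unless we say
otherwise, and then all states lie in $I$.

Once the data off the root are fixed, the sum $S_s$ in (\ref{eqn:root}) is a
continuous function of $y_0,\ldots,y_{s-1}$. For $y\in\R^{n+1}$ and $u\in\R^n$
define
\begin{equation}\label{eqn:Q}
Q_n(y|u)=\frac12 1_I(y_0)\,\E\prod_{s<n}
\varphi_\delta\big(y_{s+1}-\lambda f(y_s)-\sigma u_s-\sigma S_s(y)\big),
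\end{equation}
where the expectation is over the data off the root. This function is bounded,
and continuous on $\{y_0\in I\}$. Its integral over $y_n\in\R$ is $Q_{n-1}$,
where $Q_{-1}=1$.

The tree structure enters through the following observation. In (\ref{eqn:Q})
the sequence $y$ is fixed, and the branches rooted at the children are driven by
the deterministic controls $f(y)=(f(y_s))_s$. Therefore
\begin{equation}\label{eqn:cavity}
\begin{gathered}
\text{in (\ref{eqn:Q}), the trajectories $(x_v(s))_{s<n}$, $v\in\mathcal C$,}\\
\text{are independent with density $Q_{n-1}(\,\cdot\,|f(y))$.}
\end{gathered}
\end{equation}

A {\em policy} $\pi$ is a sequence of Borel maps $\pi_s:\R^{s+1}\to I$. It
prescribes the controls $u_s=\pi_s(y_0,\ldots,y_s)$. Conditioning on the data
off the root, we see that $(y_0,\ldots,y_n)$ then has density
$$p_n^\pi(y)=Q_n(y|\pi(y)).$$
We write $q_s=p_s^\pi/p_{s-1}^\pi$ for the conditional density of $y_s$ given
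$y_0,\ldots,y_{s-1}$.

\subsection{The two theorems on branches}
Let $r\ge0$ be an integer. In an {\em $r$-experiment}, all the data of a branch
and the controls $u_s$, $s<r$, are frozen at arbitrary values in $I$, while the
remaining controls are independent and uniform on $I$. In a
{\em $(-1)$-experiment}, $y_0$ and all the controls are independent and uniform
on $I$, and the other data are frozen.

\begin{theo}\label{theo:gap}
The following hold in every $r$-experiment.
\begin{enumerate}
\item[(i)] If $r\ge0$ and $j>r+3k$, then $\PP(1-y_j^2<\beta^2)\le\eps^\eta$, and
$$\E\cos(q\arccos y_j)=O(N\eps^\eta)\quad\text{for all integers } q\ge1.$$
\item[(ii)] Let $j\ge0$, and assume that $r=-1$ or $j>r+4k$. Let
$0<\vartheta\le 1/N$, and let $\xi_0,\ldots,\xi_{j+\ell}$ be real numbers with
$|\xi_j|\ge\vartheta$ and $|\xi_s|\le\vartheta$ for $s>j$. Then
$$\Big|\E\exp\Big(i\sum_{s\le j+\ell}\xi_sf(y_s)\Big)\Big|\le 1-2\vartheta^7.$$
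\end{enumerate}
\end{theo}

It is important that (ii) imposes no upper bound on $\xi_0,\ldots,\xi_j$.

\begin{theo}\label{theo:smooth}
The following hold for every $n\ge0$ and every policy $\pi$.
\begin{enumerate}
\item[(i)] If a policy $\pi'$ differs from $\pi$ only at one index $t\ge n-m$,
then $\|p_n^\pi-p_n^{\pi'}\|_1\le\kappa$.
\item[(ii)] We have $\int\sup_{y_n}p_n^\pi(y)\,dy_0\cdots dy_{n-1}\le1/\sigma$.
In particular $\E\sup_{y_n} q_n\le 1/\sigma$, and the density of $y_n$ is at
most $1/\sigma$.
\end{enumerate}
\end{theo}

\section{Proof of the Main Theorem}\label{sec:main}
In this section we take Theorems~\ref{theo:gap} and~\ref{theo:smooth} for
granted. Write $\mu_s=T^s_*\Leb$, and let $\mu$ be a natural measure.

\subsection{The law and the entropy of one site}
In the noisy system, choose a neighbor $v'$ of $v$ and condition on all the data
on the side of $v'$ of the edge $vv'$. Then $f(x_{v'}(s))$ is a continuous
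function of $x_v(0),\ldots,x_v(s-1)$. So the law of the trajectory of $v$ is a
mixture of the laws $p_n^\pi$.

By Theorem~\ref{theo:smooth}~(ii), $x_v(s)$ has density at most $1/\sigma$. This
bound survives mixtures and weak limits, so it holds for each $\mu_s$ and for
$\mu$.

Let $s\ge4k$ and $r=s-3k-1$. In a given policy, replace the controls
$u_r,\ldots,u_{s-1}$ by constants, one at a time, and then average over the
constants. By Theorem~\ref{theo:smooth}~(i), this changes $p_s^\pi$ by at most
$m\kappa$ in $L^1$. Conditionally on the data, the modified branch is an
$r$-experiment. Applying Theorem~\ref{theo:gap}~(i) and letting $\delta\to0$, we
obtain for $s\ge4k$ and $q\ge1$
\begin{align}
\label{eqn:irregular}
\mu_s(1-x_v^2<\beta^2)&=O(Nd^{-1/10}),\\
\label{eqn:cos}
\int\cos(q\arccos x_v)\,d\mu_s&=O(Nd^{-1/10}).
\end{align}
The estimate (\ref{eqn:cos}) passes to $\mu$. The Erd\H os--Tur\'an inequality
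says that a probability measure $\nu$ on the circle differs from the uniform one
on each arc by $O(1/H+\sum_{q=1}^H|\widehat\nu(q)|/q)$, for every integer
$H\ge1$. We apply it with $H=d$ to the law of $\pm\arccos x_v$, the sign being
random. Together with (\ref{eqn:sizes}), this proves the assertions of (i) on
the law of $x_v$.

\begin{proof}[Proof of the Main Theorem (ii)]
Let $[y]$ denote the one of the $K$ intervals which contains $y$. Under any
policy, Jensen's inequality and Theorem~\ref{theo:smooth}~(ii) give
$$H\big([y_s]\,\big|\,y_0,\ldots,y_{s-1}\big)\ge
-\E\log\Big(\frac2K\sup q_s\Big)\ge\log\frac{K\sigma}2.$$
So any $L$ consecutive symbols $[y_s]$ have joint entropy at least
$L\log(K\sigma/2)$. This inequality is preserved by mixtures, since entropy is
concave. It is also preserved by the weak limits leading to $\mu_s$ and to
$\mu$, since the one-site marginals of these measures have no atoms. Dividing by
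$L$ and letting $L\to\infty$ completes the proof.
\end{proof}

\subsection{Finite dimensional marginals}
\begin{proof}[Completion of the proof of the Main Theorem (i)]
Let $\Lambda$ be a ball of radius $R$, and let $\Sigma$ be the concentric sphere
of radius $R+1$. We shall find $C,b>0$, independent of $n$ and $\delta$, such
that
\begin{equation}\label{eqn:holder}
\PP(x_\Lambda(n)\in E)\le C|E|^b
\end{equation}
for all $n>R$ and all Borel sets $E\subset\R^\Lambda$, where $|E|$ is the
Lebesgue measure. For open sets this inequality passes to $\mu_n$ and then to
$\mu$, which gives absolute continuity.

The vertices $v'\in\Sigma$ are the roots of disjoint branches. Fix the data in
$\Lambda$. The control $u^{v'}_s$ of each of these branches is then a function
of the states on $\Sigma$ before time $s$. As in (\ref{eqn:Q}), the trajectories
on $\Sigma$ have joint density $\prod_{v'}Q_n(x_{v'}|u^{v'})$. Hence, given the
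earlier states on $\Sigma$, the variables $x_{v'}(s)$ are independent, with
densities $q^{v'}_s=Q_s(x_{v'}|u^{v'})/Q_{s-1}(x_{v'}|u^{v'})$. Conditioning on
all the data outside the branch of $v'$, we get $\E\sup q_s^{v'}\le1/\sigma$
from Theorem~\ref{theo:smooth}~(ii).

Let $n_0=n-R-1$, and let $X\in I^L$ be the vector of all $x_{v'}(s)$ with
$v'\in\Sigma$ and $n_0\le s<n$. Condition on the data in $\Lambda$ and on the
states on $\Sigma$ before time $n_0$. Then $x_\Lambda(n)=\Pi(X)$ for a
polynomial map $\Pi$, and $X$ has density $\prod q_s^{v'}$. So for every $K>1$,
\begin{equation}\label{eqn:Pi}
\PP(x_\Lambda(n)\in E)\le\frac{L}{\sigma K}+K^L\sup_\Pi|I^L\cap\Pi^{-1}(E)|.
\end{equation}

For $v\in\Lambda$, let $g(v)$ be the distance from $v$ to $\Sigma$. Choose
$v'\in\Sigma$ at this distance, and put $X_v=x_{v'}(n-g(v))$. An influence
crosses at most one edge per unit of time. So $\Pi_v$ is a polynomial in $X_v$
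of degree $2^{g(v)}$, with leading coefficient $\pm(a\sigma)^{2^{g(v)}-1}$.
Moreover, $\Pi_v$ does not involve $X_{v''}$ if $v''\ne v$ and
$g(v'')\le g(v)$.

Thus, when the other coordinates of $X$ are fixed, the map
$(X_v)\mapsto(\Pi_v)$ is triangular, has multiplicity at most
$\prod_v2^{g(v)}$, and has Jacobian $\prod_v\partial\Pi_v/\partial X_v$. If the
factor with index $v$ has modulus less than $\rho<1$, then $X_v$ is within
$C\rho^{2^{-R-1}}$ of one of its roots. It follows that
$$|I^L\cap\Pi^{-1}(E)|\le C\big(\rho^{2^{-R-1}}+\rho^{-\#\Lambda}|E|\big),$$
where $C$ depends only on $R$, $d$ and $\eps$. Taking $\rho$ and $1/K$ to be
suitable small powers of $|E|$ in this inequality and in (\ref{eqn:Pi}), we
obtain (\ref{eqn:holder}).
\end{proof}

\subsection{Lyapunov exponents}
For an invertible matrix $B$, let
$\mathcal L(B)=\max_{q\ge0}\log\|\wedge^qB^{-1}\|$. Then
$\mathcal L(BB')\le\mathcal L(B)+\mathcal L(B')$. Applying Hadamard's inequality
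to the columns of $B$ of norm less than one, we get
\begin{equation}\label{eqn:hadamard}
\sum_v\log^+\frac1{\|Be_v\|}\le\mathcal L(B).
\end{equation}

\begin{proof}[Proof of the Main Theorem (iii)]
We claim that for all $s_0\ge0$ and $n\ge1$,
\begin{equation}\label{eqn:lyap}
\int\log^+\frac{2^n}{\|DT^n(x)e_v\|}\,d\mu_{s_0}=O(nN^2d^{-1/10}+N^2).
\end{equation}
For fixed $s_0$ and $n$, everything here depends only on a finite ball around
$v$. There are finite $d$-regular graphs of arbitrarily large girth~\cite{ES},
so we may compute on such a graph, with $x(0)$ uniformly distributed and
$x(s)=T^sx(0)$. Let $V$ be the number of its vertices.

We have $DT(x)=\mathcal A\diag(f'(x_v))$, where
$\|\mathcal A-\mathrm{Id}\|\le2\eps$. Let
$$\omega_v(s)=\max\big(\beta,\sqrt{1-x_v(s)^2}\big),\qquad
W_s=\diag(\omega_v(s)).$$
Then
$$B_s:=\tfrac12W_{s+1}^{-1}DT(x(s))W_s=(W_{s+1}^{-1}\mathcal AW_{s+1})
\diag(b_v(s)),\quad b_v(s)=-\frac{ax_v(s)\omega_v(s)}{\omega_v(s+1)}.$$
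The first factor is $\mathrm{Id}+O(\eps/\beta)$, so
$$\mathcal L(B_s)\le O(V\sqrt\eps)+\sum_v\log^+(1/|b_v(s)|).$$
Note that $1-x_v(s+1)^2=4x_v(s)^2(1-x_v(s)^2)+O(\eps)$. So if
$1-x_v^2\ge\beta^2$ at both times $s$ and $s+1$, then
$|b_v(s)|=1+O(\eps^{2\eta})$. In all cases $|b_v(s)|\ge\beta|x_v(s)|$, hence
$$\log^+(1/|b_v(s)|)\le O(N)+\log^+(\sigma^2/|x_v(s)|).$$
The last term has mean at most $2\sigma$, since $x_v(s)$ has density at most
$1/\sigma$. Thus $\E\mathcal L(B_s)=O(VN)$ for all $s$, and by
(\ref{eqn:irregular}), $\E\mathcal L(B_s)=O(VN^2d^{-1/10})$ for $s\ge4k$.
For $B=B_{s_0+n-1}\cdots B_{s_0}$ we have
$\|DT^n(x(s_0))e_v\|\ge2^n\beta\|Be_v\|$. So (\ref{eqn:lyap}) follows from
(\ref{eqn:hadamard}) on averaging over $v$.

The integrand in (\ref{eqn:lyap}) is non-negative and lower semicontinuous, so
the same bound holds for $\mu$. By Fatou's lemma and (\ref{eqn:sizes}), the
integral of $(\log2-\chi_v)^+$ is at most $d^{-2c}$, both for $\mu$ and for
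$\Leb=\mu_0$. It remains to apply Markov's inequality.
\end{proof}

\section{Dynamics of the root under random controls}\label{sec:random}
This section contains the proof of Theorem~\ref{theo:gap}. In
\S\ref{subsec:binding} we show that for a time comparable to $N$, a perturbation
of the root doubles at each step in spite of the reaction of the other sites.
This is used in \S\ref{subsec:return} to estimate returns to the critical
region, and in \S\ref{subsec:shift} to move the orbit without changing its law.

\subsection{Binding in the angular coordinate}\label{subsec:binding}
By (\ref{eqn:root}),
\begin{equation}\label{eqn:rho}
y_{s+1}=1-2y_s^2+\rho_s,\qquad|\rho_s|\le5\eps.
\end{equation}
We write $y_s=-\cos\theta_s$ with $\theta_s\in\R/2\pi\Z$. Given $\theta_0$, the
later angles are specified by the rule that $\theta_{s+1}\in[0,\pi]$ if
$\sin2\theta_s\ge0$, and $\theta_{s+1}\in[-\pi,0]$ otherwise. Put
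$w_s=|\sin\theta_s|$. Since $\arccos$ is $1/2$-H\"older, (\ref{eqn:rho}) gives
\begin{align}
\label{eqn:double}
\theta_{s+1}&=2\theta_s+O(\sqrt\eps),\\
\label{eqn:w}
w_{s+1}^2&=4y_s^2w_s^2+O(\eps).
\end{align}
A time $s$ is called {\em regular} if $w_s\ge\beta$, and {\em irregular}
otherwise.

\begin{lemm}\label{lem:binding}
Consider two orbits of a branch which agree off the root at time $b$, and which
receive the same controls and noise from time $b$ on. Let $\theta_s$ and
$\theta'_s$ be the angles of their roots, and let $\theta_b'=\theta_b+\alpha$
with $\alpha\in\R$. Assume that $n\le b+k+\ell$ and that the times $b,\ldots,n$
are regular for the first orbit. Then
$$\theta_s'=\theta_s+2^{s-b}\alpha\,(1+O(\eps^\eta)) \pmod{2\pi},
\qquad b\le s\le n.$$
\end{lemm}

\begin{proof}
We may assume $\alpha\ne0$. Let $A_s=2^{s-b}|\alpha|$. Starting from
$\alpha_b=\alpha$, we construct real numbers $\alpha_{s+1}=2\alpha_s+e_s$ with
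$\theta'_s=\theta_s+\alpha_s$. Suppose that this has been done up to a time
$s<n$, and that $|\alpha_t|\le2A_t$ for $b\le t\le s$. By (\ref{eqn:double}) we
can always take $e_s=O(\sqrt\eps)$. Let us show that if $A_s\le\beta/20$, then
we can take $e_s=O(\eps^{2\eta}A_s)$.

Let $E_t$ be the largest difference between the two orbits at time $t$ over the
vertices other than the root. Then $E_b=0$ and $E_{t+1}\le4E_t+8\sigma A_t$, so
$$E_s\le4\sigma2^{s-b}A_s=O(\eps^{-2\eta}A_s).$$
By (\ref{eqn:root}), the remainders in (\ref{eqn:rho}) therefore satisfy
$$|\rho_s'-\rho_s|=O(\eps A_s+\eps E_s)=O(\eps^{1-2\eta}A_s).$$
Assume that $\theta_{s+1}\in(0,\pi)$, the other case being symmetric. Since
$s+1$ is regular, (\ref{eqn:double}) shows that $\sin\phi\ge\beta/2$ for all
$\phi$ between $2\theta_s$ and $2\theta_s+2\alpha_s$. For such
$\phi\in(0,\pi)$ and for $|\rho|\le5\eps$, the function
$H(\phi,\rho)=\arccos(\cos\phi-\rho)-\phi$ satisfies
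$$\partial_\phi H=O(\eps/\beta^2)=O(\eps^{2\eta}),\qquad
\partial_\rho H=O(1/\beta).$$
So $e_s=H(2\theta_s+2\alpha_s,\rho'_s)-H(2\theta_s,\rho_s)$ is as required.

Since $A_t$ grows geometrically, the two estimates give
$$\Big|\frac{\alpha_{s+1}}{2^{s+1-b}\alpha}-1\Big|\le
\sum_{t=b}^s\frac{|e_t|}{A_t}
=O(N\eps^{2\eta})+O(\sqrt\eps/\beta)=O(\eps^\eta).$$
In particular $|\alpha_{s+1}|\le2A_{s+1}$, and the induction continues.
\end{proof}

\subsection{Returns to the critical region}\label{subsec:return}
Fix an $r$-experiment. If $r\ge0$, we take $\theta_0\in[0,\pi]$. If $r=-1$, we
change the law of $y_0$ by taking $\theta_0$ uniform on the circle. This change
will be undone at the end of the section. A time $s\ge0$ is called
{\em $p$-late} if $r=-1$ or $s>r+pk$.

Suppose that the control $u_{b-1}$ is changed by $\Delta$, staying in $I$, and
that $b$ is regular before the change. Then $y_b$ changes by $\sigma\Delta$,
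the angle $\theta_b$ stays in the same half circle, and no other site is
affected at time $b$. Since $w_b^2$ changes by $O(\sigma)$, the mean value
theorem gives
\begin{equation}\label{eqn:kick}
\frac{\sin\theta_b'}{\sin\theta_b}=1+O(\eps^{2\eta}),\qquad
\theta_b'-\theta_b=\frac{\sigma\Delta}{\sin\theta_b}\,(1+O(\eps^{2\eta})).
\end{equation}

\begin{lemm}\label{lem:return}
A $2$-late time is irregular with probability at most $\eps^\eta$.
\end{lemm}

\begin{proof}
Call $n$ a {\em return} if $n$ is regular and $n+1$ is not. In this case
(\ref{eqn:w}) gives $4y_n^2w_n^2\le1.1\beta^2$. Hence $y_n^2\le0.3$, so
$w_n^2\ge0.7$, and so $|y_n|\le\beta$.

{\bf Claim.} A $1$-late time $n$ is a return with probability
$O(N\eps^{2\eta})$.

Let $b_0=\max(n-k,0)$. For $b_0\le b\le n$, let $Y_b$ be the event that $n$ is a
return and $b$ is the least integer in $[b_0,n]$ for which $b,\ldots,n$ are all
regular. It suffices to show that $\PP(Y_b)=O(\eps^{2\eta})$.

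Assume first that $b\ge1$. Then $u_{b-1}$ is one of the random controls. Fix all
the other random variables, and let $U$ be the set of values of $u_{b-1}$ for
which $Y_b$ occurs. We may assume that $U\ne\emptyset$. Let
$D=\sigma2^{n-b}/w_b$, evaluated at some point of $U$. By (\ref{eqn:kick}) and
Lemma~\ref{lem:binding}, the angles $\theta_n$ corresponding to $u,u'\in U$
differ by $\pm D|u-u'|(1+O(\eps^\eta))$ modulo $2\pi$. Both angles are within
$2\beta$ of $\pm\pi/2$, so $|u-u'|\notin[5\beta/D,1/D]$. Covering $I$ by at most
$2D+1$ intervals of length $1/D$, we obtain
$$|U|\le10\beta+5\beta/D.$$
If $b=n-k$, then $D\ge1$. Otherwise $b-1$ is irregular, so $w_b\le3\beta$ by
(\ref{eqn:w}). The same formula gives $w_{s+1}\le2w_s(1+O(\eps^{2\eta}))$ at
regular times $s$, so $2^{n-b}w_b\ge1/2$ and $D\ge\sigma/(18\beta^2)$. In both
cases
$$\PP(Y_b)=O(\beta+\beta^3/\sigma)=O(\eps^{1/6-3\eta})=O(\eps^{2\eta}).$$
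If $b=0$, then $r=-1$. We vary $\theta_0$ instead of a control, and the same
argument with $D=2^n$ gives $\PP(Y_0)=O(\beta)$. The claim is proved.

If $t$ is irregular, then $y_{t+1}\le0$. Since $1+f(y)\ge2(1-y^2)$ on $I$,
(\ref{eqn:root}) then gives
\begin{equation}\label{eqn:escape}
w_{t+1}^2\ge1+y_{t+1}\ge\tfrac32w_t^2+\sigma(1+u_t).
\end{equation}
Now let $s$ be $2$-late and let $s_0=\max(s-k,0)$. If $s$ is irregular, then
either there is a return in $[s_0,s)$, or all of $s_0,\ldots,s$ are irregular.
By the claim, the first event has probability $O(N^2\eps^{2\eta})$. If $s<k$,
then $r=-1$, and the second event has probability at most
$\PP(w_0<\beta)=O(\beta)$. If $s\ge k$, then by (\ref{eqn:escape}) the second
event implies
$$1+u_{s-k}\le(2/3)^{k-1}\beta^2/\sigma=O(\eps^{1/2}\eps^{-2/5}),$$
which has probability $O(\eps^{1/10})$. The sum of these bounds is less than
$\eps^\eta$.
\end{proof}

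\subsection{Shifting the angle}\label{subsec:shift}
\begin{lemm}\label{lem:shift}
Let $j$ be $3$-late, let $b=\max(j-k,0)$ and let $0<h\le2\pi$. There is a
sequence $(\theta'_s)$, defined on the same probability space as $(\theta_s)$
and having the same law, such that $\theta_s'=\theta_s$ for $s<b$ and such that,
outside an event of probability $O(N\eps^\eta)$,
$$\theta'_s=\theta_s+2^{s-j}h\,(1+O(\eps^\eta))\pmod{2\pi},
\qquad b\le s\le j+\ell.$$
\end{lemm}

\begin{proof}
By Lemma~\ref{lem:return}, the times $b,\ldots,j+\ell$ are all regular outside
an event of probability $O(N\eps^\eta)$. If $b=0$, then $r=-1$. We rotate
$\theta_0$ by $2^{-j}h$ and apply Lemma~\ref{lem:binding}.

If $b\ge1$, let $\theta^*$ be the value which $\theta_b$ would take for
$u_{b-1}=0$, and let $\Delta=2^{-k}\sigma^{-1}h\sin\theta^*$. Identify $I$ with
$\R/2\Z$ and replace $u_{b-1}$ by $u_{b-1}+\Delta$. As $\Delta$ does not depend
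on $u_{b-1}$, this transformation preserves the probability measure. Since
$|\Delta|\le2\pi\eps^\eta$, a reduction modulo $2$ is needed only with
probability $O(\eps^\eta)$. Outside the two exceptional events,
(\ref{eqn:kick}) gives $\theta_b'-\theta_b=2^{-k}h(1+O(\eps^{2\eta}))$, and
Lemma~\ref{lem:binding} applies again.
\end{proof}

\begin{lemm}\label{lem:orth}
Let $j$ be $3$-late and let $q\ge1$ be an integer. Then
$\E e^{iq\theta_j}=O(N\eps^\eta)$, and
$\E e^{iq(\theta_j\pm\theta_s)}=O(N\eps^\eta)$ for $0\le s<j$.
\end{lemm}

\begin{proof}
Apply Lemma~\ref{lem:shift}. For the first expectation, and for the second when
$s<b$, take $h=\pi/q$. In the remaining case take $h=\pi/(q(1\pm2^{s-j}))$.
Outside the exceptional event the phase changes by $\pi+O(\eps^\eta)$, while its
law is unchanged. So each expectation is within $O(N\eps^\eta)$ of its negative.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:gap}}
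Part (i) is contained in Lemmas~\ref{lem:return} and~\ref{lem:orth}. To prove
(ii), let $\Phi=\sum_s\xi_sf(y_s)$ and $b=\max(j-k,0)$. The function
$$h\mapsto\sum_{s=b}^{j+\ell}\xi_s^2\sin^2(2^{s-j}h)$$
vanishes at $0$ and is at least $\vartheta^2$ at $\pi/2$. Choose
$h\in(0,\pi/2]$ at which it equals $\vartheta^2$, and put $h_s=2^{s-j}h$. Let
$\Phi'$ be the value of $\Phi$ on the sequence $(\theta'_s)$ given by
Lemma~\ref{lem:shift}.

We have $|\xi_s|h_s\le2^{\ell+1}\vartheta$ for $b\le s\le j+\ell$. For $s\le j$
this follows from $h_s\le2\sin h_s$, and for $s>j$ from $|\xi_s|\le\vartheta$.
Since
$$f(-\cos(\theta+\alpha))-f(-\cos\theta)=a\sin\alpha\,\sin(2\theta+\alpha),$$
we obtain, outside the exceptional event of Lemma~\ref{lem:shift},
$$\Phi'-\Phi=\Psi+O(N2^\ell\eps^\eta\vartheta)=\Psi+o(\vartheta),\qquad
\Psi=a\sum_{s=b}^{j+\ell}\xi_s\sin h_s\,\sin(2\theta_s+h_s).$$
By the Cauchy--Schwarz inequality, $|\Psi|=O(\sqrt N\vartheta)=o(1)$ everywhere.
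All times $s\ge b$ are $3$-late, so Lemma~\ref{lem:orth} with $q=2$ and $q=4$
gives
$$\E\Psi^2=\big(a^2/2+O(N^2\eps^\eta)\big)\vartheta^2=(2+o(1))\vartheta^2.$$
The exceptional event contributes $O(N^2\eps^\eta\vartheta^2)$ to this
expectation. Hence $\E|e^{i\Phi'}-e^{i\Phi}|^2\ge\vartheta^2$. On the other
hand, $\Phi$ and $\Phi'$ have the same law, so
$$\E|e^{i\Phi'}-e^{i\Phi}|^2\le4\,\E|e^{i\Phi}-\E e^{i\Phi}|^2
\le8\,(1-|\E e^{i\Phi}|).$$
Thus $1-|\E e^{i\Phi}|\ge\vartheta^2/8$. This proves (ii) when $r\ge0$.

When $r=-1$, we have proved this inequality with $y_0$ distributed by the
arcsine law. The density of that law belongs to $L^{3/2}(I)$, and
\begin{equation}\label{eqn:gapformula}
1-|\E e^{i\Phi}|=\min_{\phi\in\R}\E\big(1-\cos(\Phi-\phi)\big).
\end{equation}
So H\"older's inequality gives $\vartheta^2=O((1-|\E e^{i\Phi}|)^{1/3})$ when
$y_0$ is uniform. Since $\vartheta\le1/N$, part (ii) follows in this case too.
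\qed

\section{From the children to the root}\label{sec:induction}
We prove Theorem~\ref{theo:smooth} by induction on $n$. It is trivial for $n=0$.
Throughout this section we assume that it holds at the times $0,\ldots,n$, and
we prove it at time $n+1$.

Fix $t\ge0$ with $n+1-m\le t\le n$, and put
$$r=\max(t-4k-1,-1),\qquad M=n-r,\qquad J=4M+1,\qquad\tau=d^{-1/3}.$$
Then $r<t$, and $M$ and $J$ are $O(N)$. For
$\xi=(\xi_{r+1},\ldots,\xi_n)\in\R^M$ define
$$F(\xi;y_0,\ldots,y_r;u)=\int\exp\Big(i\sum_{r<s\le n}\xi_sf(y_s)\Big)
Q_n(y|u)\,dy_{r+1}\cdots dy_n,$$
and let
$$A=\Big(\int|F|^J\,d\xi\Big)^{1/J},\qquad B=\sup_{\xi:\,|\xi_t|\ge\tau}|F|.$$
Since $F$ is continuous, $A$ and $B$ are lower semicontinuous functions of
$(y_0,\ldots,y_r;u)\in I^{r+1}\times I^n$. They will be estimated in
\S\ref{subsec:two}. First we show that the estimates for different children can
be multiplied, although the children interact through the root.

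\subsection{A product inequality}
An {\em $r$-policy} is a policy whose controls depend only on $y_0,\ldots,y_r$.
For a lower semicontinuous function $H:I^{r+1}\times I^n\to[0,\infty]$, let
$$\|H\|=\sup_\pi\int H(y;\pi(y))\,dy_0\cdots dy_r,$$
where $\pi$ runs over all $r$-policies. Let $H_r$ be the supremum of $H$ over
the controls $u_s$ with $s\ge r$. When $r=-1$, we have $H_r=\|H\|$.

Let $\pi$ be any policy for the root. For $0\le s\le r+1$ put
$$R_s=\frac121_I(y_0)\prod_{j<s}\varphi_\delta\Big(y_{j+1}-\lambda f(y_j)
-\sigma\pi_j(y)-\sigma\sum_{v\in\mathcal C}f(y_j^v)\Big),$$
where the variables $y^v_j\in I$ stand for the states of the children.

\begin{lemm}\label{lem:product}
Let $H^v$, $v\in\mathcal C$, be functions as above with $\|H^v\|<\infty$. Then
$$\int R_{r+1}\prod_{v\in\mathcal C}H^v_r(y^v;f(y))\le
\prod_{v\in\mathcal C}\|H^v\|,$$
where the integral is over $y_0,\ldots,y_{r+1}$ and over all
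$y_0^v,\ldots,y_r^v$.
\end{lemm}

\begin{proof}
The case $r=-1$ is trivial, so let $r\ge0$. By monotone convergence we may
assume that the functions are bounded. We use backward induction, as in dynamic
programming. For each $H=H^v$ and $s=r-1,\ldots,0$, let
$$H_s(y_0,\ldots,y_s;u_0,\ldots,u_{s-1})=
\sup_{u_s\in I}\int_IH_{s+1}\,dy_{s+1}.$$
By Fatou's lemma all these functions are lower semicontinuous. So each supremum,
including the one defining $H_r$, may be taken over rational controls. Choosing
at each stage the first rational value which is almost optimal, we obtain a
Borel $r$-policy. This shows that $\int H_0\,dy_0\le\|H\|$.

Let $Z_s$ be the integral of $R_s\prod_vH_s^v(y^v;f(y))$ over all the variables
with time index at most $s$. Integrating out $y_{r+1}$, we see that the left
hand side in the lemma equals $Z_r$. In $Z_{s+1}$, the variable $y_{s+1}$ occurs
only in the last factor of $R_{s+1}$, whose integral is $1$. The variable
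$y_{s+1}^v$ occurs only in $H^v_{s+1}$, whose integral is at most $H_s^v$. Thus
$Z_{s+1}\le Z_s$, and $Z_r\le Z_0=\prod_v\int H_0^v\,dy_0^v$.
\end{proof}

\subsection{Two estimates for a single branch}\label{subsec:two}
If $\pi$ is an $r$-policy, then $F(\xi;y;\pi(y))=p_r^\pi(y)\,\psi(\xi)$, where
$\psi$ is the conditional characteristic function of $(f(y_s))_{r<s\le n}$ given
$y_0,\ldots,y_r$.

\begin{lemm}\label{lem:A}
$\|A\|\le1/\sigma$.
\end{lemm}

\begin{proof}
Fix an $r$-policy. We must bound $\E\|\psi\|_J$. Let $g$ be the conditional
density of $(f(y_s))_{r<s\le n}$, and let $p=1+1/(4M)$ be the exponent conjugate
to $J$. By the Hausdorff--Young inequality,
$$\|\psi\|_J\le(2\pi)^{M/J}\|g\|_p\le2\|g\|_p.$$
The value of $g$ at a point is the sum of $\prod_sq_s/|f'(y_s)|$ over at most
$2^M$ preimages, and $|f'(y)|\ge2|y|$ on $I$. By convexity and a change of
variables, followed by H\"older's inequality,
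$$\E\|g\|_p^p\le\E\prod_{r<s\le n}\Big(\frac{q_s}{|y_s|}\Big)^{1/(4M)}
\le\max_s\E\Big(\frac{q_s}{|y_s|}\Big)^{1/4}.$$
By part (ii) of the induction hypothesis, $\E q_s^{1/2}\le\sigma^{-1/2}$ and
$\E|y_s|^{-1/2}\le4/\sigma$. So the right hand side is at most $2\sigma^{-3/4}$
by the Cauchy--Schwarz inequality. Hence
$\E\|\psi\|_J\le4\sigma^{-3/4}\le1/\sigma$.
\end{proof}

\begin{lemm}\label{lem:B}
$\|B\|\le1-\gamma\tau^2/8$.
\end{lemm}

\begin{proof}
Fix an $r$-policy $\pi$. For $t\le j\le n$ let
$$\vartheta_j=N^{-8^{1+(j-t)/\ell}},\qquad r_j=\max(j-4k-1,-1),\qquad
n_j=\min(j+\ell,n).$$
Then $\vartheta_j^7\ge\gamma$, $r_j\ge r$ and $n_j-r_j\le m$. In the {\em $j$-th
modification} of the branch, we replace the controls $u_s$, $s\ge r_j$, by
independent uniform variables. This has no effect on $y_0,\ldots,y_r$. By part
(i) of the induction hypothesis, used at most $m$ times, it changes the law of
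$(y_0,\ldots,y_{n_j})$ by at most $m\kappa$ in $L^1$. Let $\Delta_j$ be the
$L^1$ distance between the two conditional laws of this vector given
$y_0,\ldots,y_r$. Then $\E\Delta_j\le m\kappa$.

Let $|\xi_t|\ge1$, and let $j$ be the largest index in $[t,n]$ with
$|\xi_j|\ge\vartheta_j$. Put $\xi_s=0$ for $s\notin(r,n]$. Then
$|\xi_s|\le\vartheta_j$ for $s>j$, and
$$\sum_{s>j+\ell}|\xi_s|\le m\vartheta_j^8\le\vartheta_j^7.$$
In the $j$-th modification, condition on all the data, except for $y_0$ if
$r_j=-1$. This determines $y_0,\ldots,y_r$ and produces an $r_j$-experiment, to
which Theorem~\ref{theo:gap}~(ii) applies with $\vartheta=\vartheta_j$.
Therefore, almost surely,
$$|\psi(\xi)|\le(1-2\vartheta_j^7)+\Delta_j+\vartheta_j^7
\le1-\gamma+\sum_{s=t}^n\Delta_s.$$
The last expression does not depend on $\xi$. As $\psi$ is continuous, the bound
holds almost surely for all $\xi$ with $|\xi_t|\ge1$ simultaneously. By
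(\ref{eqn:sizes}),
\begin{equation}\label{eqn:unitfreq}
\E\inf_{|\xi_t|\ge1}(1-|\psi(\xi)|)\ge\gamma-m^2\kappa\ge\gamma/2.
\end{equation}

Finally, let $q=\lceil1/\tau\rceil\le2/\tau$. Since $1-\cos qx\le q^2(1-\cos x)$,
the formula (\ref{eqn:gapformula}) gives
$1-|\psi(q\xi)|\le q^2(1-|\psi(\xi)|)$. If $|\xi_t|\ge\tau$ then
$|q\xi_t|\ge1$, so the lemma follows from (\ref{eqn:unitfreq}).
\end{proof}

\subsection{Proof of Theorem~\ref{theo:smooth}}
Let $\pi$ be a policy. For any {\em real} number $z$, let $p^z(y)$ be the value
of $Q_{n+1}(y|u)$ at $u_t=z$ and $u_s=\pi_s(y)$, $s\ne t$. Then
\begin{equation}\label{eqn:marginal}
\int_{\R^{n+1-t}}p^z(y)\,dy_{t+1}\cdots dy_{n+1}=p_t^\pi(y_0,\ldots,y_t)
\quad\text{for every }z\in\R.
\end{equation}
We shall show that, as a function of $z$, $p^z(y)$ contains almost no
frequencies larger than $\tau$.

In the formula (\ref{eqn:Q}) for $Q_{n+1}$, write each factor with $r<s\le n$ as
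$$\varphi_\delta(x)=\frac1{2\pi\sigma}\int\widehat\varphi(\delta\xi_s/\sigma)\,
e^{-i\xi_sx/\sigma}\,d\xi_s,$$
where $\widehat\varphi$ is the characteristic function of $\varphi$. By
(\ref{eqn:cavity}), integration over the states of a child at the times
$r+1,\ldots,n$ produces one factor $F$. Thus
\begin{equation}\label{eqn:fourier}
p^z(y)=\int_{\R^M}e^{iz\xi_t}\,\Gamma(y,\xi)\,d\xi,
\end{equation}
where $\Gamma$ does not depend on $z$ and
$$|\Gamma(y,\xi)|\le\sigma^{-M}\int R_{r+1}\prod_{v\in\mathcal C}
|F(\xi;y^v;f(y))|\,dy_0^v\cdots dy_r^v.$$
Let $H^v=A$ for $J$ of the children, and $H^v=B$ for the others. By H\"older's
inequality,
$$\int_{|\xi_t|\ge\tau}|\Gamma(y,\xi)|\,d\xi\le e(y):=\sigma^{-M}\int R_{r+1}
\prod_{v\in\mathcal C}H_r^v(y^v;f(y))\,dy_0^v\cdots dy_r^v.$$
The function $e$ depends only on $y_0,\ldots,y_{r+1}$, and in particular not on
$y_{n+1}$. By Lemmas~\ref{lem:product}, \ref{lem:A} and~\ref{lem:B}, and by
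(\ref{eqn:sizes}),
\begin{equation}\label{eqn:error}
\begin{split}
\int_{I^{n+2}}e(y)\,dy&\le2^M\sigma^{-M-J}(1-\gamma\tau^2/8)^{d-1-J}\\
&\le\exp\big(O(N^2)-\gamma d^{1/3}/16\big)\le\tau.
\end{split}
\end{equation}

Fix once and for all a Schwartz function $K$ with $\int K(x)e^{-i\xi x}dx=1$ for
$|\xi|\le1$, and let $K_\tau(x)=\tau K(\tau x)$. Then $\|K_\tau\|_\infty$ and
$\|K_\tau'\|_1$ are $O(\tau)$. Convolution with $K_\tau$ in the variable $z$
does not change the part of (\ref{eqn:fourier}) with $|\xi_t|\le\tau$. Hence,
for all $y$ and $z$,
\begin{equation}\label{eqn:band}
p^z(y)=\int K_\tau(z-z')\,p^{z'}(y)\,dz'+O(e(y)).
\end{equation}

Let $\pi'$ differ from $\pi$ only at the index $t$. The densities
$p^\pi_{n+1}(y)$ and $p_{n+1}^{\pi'}(y)$ vanish off $I^{n+2}$, and they are the
values of $p^z(y)$ at $z=\pi_t(y)$ and $z=\pi_t'(y)$. These two numbers depend
only on $y_0,\ldots,y_t$ and differ by at most $2$. By (\ref{eqn:band}),
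(\ref{eqn:marginal}) and (\ref{eqn:error}),
\begin{align*}
\|p^\pi_{n+1}-p_{n+1}^{\pi'}\|_1
&\le\iint|K_\tau(\pi_t-z')-K_\tau(\pi'_t-z')|\,p_t^\pi\,dz'\,dy_0\cdots dy_t
+O(\tau)\\
&\le2\|K_\tau'\|_1+O(\tau)\le\kappa.
\end{align*}
Controls with index greater than $n$ do not affect $p_{n+1}^\pi$. So this proves
part (i) at time $n+1$.

For part (ii), take $t=n$. Then $p^z(y)=p^0(y_0,\ldots,y_n,y_{n+1}-\sigma z)$,
so $\int p^z(y)\,dz=p_n^\pi/\sigma$. By (\ref{eqn:band}),
$$\sup_{y_{n+1}}p_{n+1}^\pi(y)\le\|K_\tau\|_\infty\,p_n^\pi/\sigma+O(e(y)).$$
Integrating over $I^{n+1}$ and using (\ref{eqn:error}), we obtain the bound
$O(\tau/\sigma)\le1/\sigma$. This completes the induction step, and with it the
proofs of Theorem~\ref{theo:smooth} and of the Main Theorem. \qed

\end{document}
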